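\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\ddbar}{i\partial\bar\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathcal E}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\PSH}{\mathrm{PSH}}
\newcommand{\usc}{\mathrm{usc}}

\title{Mabuchi flatness, the rank of the space of K\"ahler metrics,\\ and toric rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study flat maps into the Mabuchi completion of the space of K\"ahler potentials of an $n$-dimensional compact K\"ahler manifold. We show that these maps are automatically plurisubharmonic, and we characterize them by a system of Monge--Amp\`ere type, answering a question of Darvas--Wu. Although the completion can contain flat convex sets of infinite dimension, we prove that its rank is at most $n+1$, with equality for every polarized manifold. We classify the flats of dimension $n+1$, and we prove that a K\"ahler metric lies on one of them if and only if it is toric.
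\end{abstract}

\section{Introduction}

Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension $n\geq 1$. We write $\omega_u:=\omega+\ddbar u$, and we consider the space of K\"ahler potentials
$$\mathcal H_\omega:=\{u\in C^\infty(X) \textup{ s.t. } \omega_u>0\}.$$
According to Mabuchi, Semmes and Donaldson \cite{Ma87,Se92,Do99}, the $L^2$ metric makes $\mathcal H_\omega$ formally a symmetric space of non-positive curvature. Its metric completion is the CAT(0) space $(\E^2,d_2)$ of finite energy potentials \cite{Da17}.

The most basic invariant of a symmetric space is its \emph{rank}: the largest $m$ for which it contains an \emph{$m$-flat}, i.e., an isometric copy of the Euclidean space $\R^m$. There are good reasons to guess that $\E^2$ has infinite rank. When $\omega$ is the curvature of a line bundle $L$, the space $\E^2$ is approximated by the spaces of Hermitian metrics on $H^0(X,L^k)$, whose ranks grow like $k^n$. Moreover, Reboulet--Witt Nystr\"om \cite{RW23} found flat convex cones of infinite dimension in this setting.

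We show that the rank is nevertheless finite, and that it equals $n+1$ for polarized manifolds. We then describe all flats of this dimension, and we determine which K\"ahler metrics lie on them.

\paragraph{Flat maps and complex Monge--Amp\`ere equations.}
It is convenient to work in the larger space $\E^1\supset\E^2$, where the Monge--Amp\`ere energy $I$ is finite. Let $\Omega\subset\R^m$ be open and convex. A map $\Omega\ni t\mapsto u_t\in\E^1$ is \emph{flat} if, for all $a,b\in\Omega$, the curve $s\mapsto u_{(1-s)a+sb}$ is the finite energy geodesic joining $u_a$ and $u_b$. Up to a linear change of variables, the $m$-flats of $\E^2$ are exactly the injective flat maps $\R^m\to\E^2$ (Lemma \ref{lem: parallel}).

Let $\Omega^\C:=\Omega+i\R^m$ and let $\pi:\Omega^\C\times X\to X$ be the projection. To any map $t\mapsto u_t$ we attach the function $U(z,x):=u_{\textup{Re}\,z}(x)$. Darvas--Wu \cite[Section 2]{DW22} considered smooth flat maps for which $U$ is assumed to be $\pi^*\omega$-plurisubharmonic (psh). They observed that then $(\pi^*\omega+\ddbar U)^{n+m}=0$, and they quantized this equation using Griffiths extremal Finsler metrics. They asked which further constraints single out the flat solutions, and suggested affinity of the energy. Our first result gives a full characterization.

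\begin{theorem}\label{thm: char}
For a map $\Omega\ni t\mapsto u_t\in\E^1$ the following are equivalent:\\
\noindent (i) the map is flat;\\
\noindent (ii) $U$ is $\pi^*\omega$-psh and $t\mapsto I(u_t)$ is affine.\\
If each $u_t$ is bounded, these are also equivalent to:\\
\noindent (iii) $U$ is $\pi^*\omega$-psh and $(\pi^*\omega+\ddbar U)^{n+1}=0$ on $\Omega^\C\times X$.
\end{theorem}

That (ii) implies (i) is elementary. The main point is that flatness, which only involves real lines in $\Omega$, forces positivity along all complex lines in $\Omega^\C$.

\paragraph{The rank of the Mabuchi completion.}
Let $NS_\R(X)\subset H^{1,1}(X,\R)$ be the real span of the first Chern classes of holomorphic line bundles. Our main result is the following.

\begin{theorem}\label{thm: rank}
If there is an injective flat map $\R^m\to\E^1$, then $m\leq n+1$. In particular, the rank of $(\E^2,d_2)$ is at most $n+1$. If $\{\omega\}\in NS_\R(X)$, then the rank is exactly $n+1$.
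\end{theorem}

Consequently, the Mabuchi completion of a polarized manifold cannot be isometrically embedded into that of any K\"ahler manifold of smaller dimension. Since geodesics of $(\E^p,d_p)$ are unique for $p>1$ \cite{DL20}, the bound $n+1$ also applies to isometric copies of normed spaces in $\E^p$.

The closest earlier works concern geodesic lines. Berndtsson \cite{Brn22} showed that sufficiently regular lines come from holomorphic vector fields, and he proved a convexity theorem of Atiyah--Guillemin--Sternberg type for velocities. Darvas--McCleerey \cite{DM25} described weak lines through their Legendre transforms, extending the correspondence of Ross--Witt Nystr\"om \cite{RWN14}. They also constructed, on arbitrary projective manifolds, lines that do not come from vector fields. Thus a flat need not carry any group action, and Theorem \ref{thm: rank} cannot be reduced to the familiar bound on the dimension of a Hamiltonian torus.

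\paragraph{Flats of top dimension and toric rigidity.}
We call $\varphi\in\PSH(X,\omega)$ \emph{polar} if the current $\omega_\varphi$ is carried by a pluripolar set. Potentials of effective $\R$-divisors are the simplest examples. Below, $\usc$ denotes upper semicontinuous regularization.

\begin{theorem}\label{thm: class}
A map $\R^{n+1}\ni t\mapsto u_t\in\E^1$ is injective and flat if and only if
\begin{equation}\label{eq: class}
u_t=\usc\Big(\sup_{\tau\in\Delta}\big(G_\tau-c(\tau)+\tau\cdot t\big)\Big),
\end{equation}
where $\Delta$ is a non-empty, bounded, relatively open convex subset of an affine hyperplane of $\R^{n+1}$ not containing $0$, the function $c:\Delta\to\R$ is convex, and $\Delta\ni\tau\mapsto G_\tau$ is an affine family of polar potentials.
\end{theorem}

For $n=1$ this should be compared with the results on lines over Riemann surfaces in \cite{DM25}.

Every polarized manifold has $(n+1)$-flats, but they typically lie entirely outside $\mathcal H_\omega$. Recall that a K\"ahler form is \emph{toric} if it admits an effective, holomorphic, Hamiltonian action of the torus $(S^1)^n$.

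\begin{theorem}\label{thm: toric}
A potential $\varphi\in\mathcal H_\omega$ lies on an $(n+1)$-flat of $\E^2$ if and only if $\omega_\varphi$ is toric. Every such flat is contained in $\mathcal H_\omega$, and its K\"ahler forms make up the orbit of $\omega_\varphi$ under the complexification of a torus as above.
\end{theorem}

Here regularity is assumed at a single point of the flat. In particular, $\mathcal H_\omega$ contains an $(n+1)$-flat precisely when $X$ is a toric manifold.

We do not determine the exact rank when $\{\omega\}\notin NS_\R(X)$. Nor do we know whether every lower dimensional flat through a point of $\mathcal H_\omega$ comes from a torus action.

\paragraph{Organization.} Section \ref{sec: motivation} describes the toric model, and Section \ref{sec: prelim} collects background from pluripotential theory. Theorem \ref{thm: char} is proved in Section \ref{sec: psh}. The upper bound of Theorem \ref{thm: rank} is proved in Section \ref{sec: rank}. Theorem \ref{thm: class} and the remaining part of Theorem \ref{thm: rank} are proved in Section \ref{sec: top}, and Theorem \ref{thm: toric} in Section \ref{sec: toric}.

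\section{Motivation: toric manifolds and branched covers}\label{sec: motivation}

Suppose that $\omega$ is toric, with moment polytope $\Delta$. The Legendre transform identifies invariant potentials with convex functions on $\Delta$, geodesics with straight segments, and $d_2$ with the $L^2$ distance \cite{Gua99}. This gives a flat convex set of infinite dimension. However, $c+sf$ is convex for all $s\in\R$ only if $f$ is affine. Hence the complete flats of this set have dimension at most $n+1$. They are generated by the complexified torus and by the constants.

Any polarized manifold has a finite map to $\C\mathbb P^n$, given by sections $s_0,\ldots,s_n$ of some $L^k$. Pulling back a toric flat gives
$$u_t=\frac1k\log\sum_{j=0}^n e^{kt_j}|s_j|^2_{h^k},\qquad t\in\R^{n+1},$$
where $h$ is a metric on $L$ with curvature $\omega$. The forms $\omega_{u_t}$ degenerate along the ramification divisor, in agreement with Theorem \ref{thm: toric}.

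For a general flat we will construct a substitute $\Delta$ for the moment polytope, and we will assign a volume to its convex subsets. A copy of $\Delta$ scaled by $\lambda$ will have volume at least $\lambda^n$, in the spirit of Okounkov's Brunn--Minkowski inequality \cite{Ok96}. On the other hand, the volumes of the cells of a grid will add up to at most $1$. Letting $\lambda\to0$ then gives $\dim\Delta\leq n$.

\section{Preliminaries}\label{sec: prelim}

For $\varphi,\psi\in\PSH(X,\omega)$, we denote by $P(\varphi,\psi)$ the largest $\omega$-psh function below $\min(\varphi,\psi)$, when there is one. A property holds \emph{q.e.} if it holds outside a pluripolar set. For a family of $\omega$-psh functions that is uniformly bounded above, the supremum agrees q.e.\ with its usc regularization \cite{BT82}.

\subsection{Non-pluripolar volumes}

Given $\varphi_1,\ldots,\varphi_n\in\PSH(X,\omega)$, let $\MA(\varphi_1,\ldots,\varphi_n)$ be the non-pluripolar product of the currents $\omega_{\varphi_j}$, divided by $\int_X\omega^n$. This measure is multilinear in the currents, is local in the plurifine topology, and does not charge pluripolar sets \cite{BEGZ10}. We write $\varphi^{(j)}$ for an entry repeated $j$ times, and we set
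$$\MA(\varphi):=\MA(\varphi^{(n)}),\qquad \vol(\varphi):=\int_X\MA(\varphi)\in[0,1].$$
The non-pluripolar part of $\omega_\varphi$ is its restriction to $\{\varphi>-\infty\}$. Hence $\varphi$ is polar if and only if $\MA(\varphi,0^{(n-1)})=0$. We will use the following results.\medskip

\noindent (V1) If $\varphi_j\leq\psi_j+C$ for all $j$, then $\int_X\MA(\varphi_1,\ldots,\varphi_n)\leq\int_X\MA(\psi_1,\ldots,\psi_n)$ (\cite{WN19}, \cite[Theorem 1.1]{DDL18}).\smallskip

\noindent (V2) If $\varphi_j^l\to\varphi_j$ in capacity (for example monotonically, a.e.), and $\chi\geq0$ is bounded and quasi-continuous, then \cite[Theorem 2.3]{DDL18}
$$\int_X\chi\,\MA(\varphi_1,\ldots,\varphi_n)\leq\liminf_l\int_X\chi\,\MA(\varphi^l_1,\ldots,\varphi^l_n).$$
For increasing sequences the integrals converge, as one sees by applying this also to $\sup\chi-\chi$ and using (V1).\smallskip

\noindent (V3) If $P(\varphi,\psi)$ exists, then $\MA(P(\varphi,\psi))$ is carried by $\{P(\varphi,\psi)=\min(\varphi,\psi)\}$ \cite[Lemma 3.7]{DDL18}.\smallskip

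\noindent (V4) If $P(\varphi,\psi)$ exists, then \cite[Theorem 5.4]{DDL21}
$$\vol(\varphi)+\vol(\psi)\leq\vol(\max(\varphi,\psi))+\vol(P(\varphi,\psi)).$$

If $u\in\E^1$, then $P(u+C,0)$ increases a.e.\ to $0$ as $C\to\infty$ \cite{Da17}. Together with (V1) and (V2), this gives
\begin{equation}\label{eq: full}
\int_X\MA(\varphi^{(j)},u^{(n-j)})=\int_X\MA(\varphi^{(j)},0^{(n-j)}),\qquad \varphi\in\PSH(X,\omega),\ 0\leq j\leq n.
\end{equation}

\subsection{Finite energy geodesics}

We refer to \cite{Da19} for the material of this subsection. The energy is determined by $I(0)=0$ and
\begin{equation}\label{eq: energy}
I(\varphi)-I(\psi)=\frac1{n+1}\sum_{j=0}^n\int_X(\varphi-\psi)\,\MA(\varphi^{(j)},\psi^{(n-j)}),\qquad\varphi,\psi\in\E^1.
\end{equation}
It is \emph{strictly monotone}: if $\varphi\leq\psi$ then $I(\varphi)\leq I(\psi)$, with equality only if $\varphi=\psi$. The class $\E^1$ is stable under $P(\cdot,\cdot)$, and it carries the metric
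\begin{equation}\label{eq: d1}
d_1(\varphi,\psi)=I(\varphi)+I(\psi)-2I(P(\varphi,\psi)),
\end{equation}
for which $\sup_X\varphi\leq C(1+d_1(0,\varphi))$.

A \emph{subgeodesic} is a curve of potentials whose complexification is $\pi^*\omega$-psh. The \emph{geodesic} $s\mapsto\varphi_s$ joining $\varphi_0,\varphi_1\in\E^1$ is the largest subgeodesic on $(0,1)$ whose upper limits at the endpoints are at most $\varphi_0$ and $\varphi_1$. It is convex in $s$, monotone in its endpoints, and a constant speed $d_1$-geodesic. The energy is affine along it. For endpoints in $\E^2$ it is the unique $d_2$-geodesic, and for bounded endpoints it solves the homogeneous Monge--Amp\`ere equation. Kiselman's minimum principle gives the formula \cite{DR16,Da19}
\begin{equation}\label{eq: roof}
\inf_{s\in[0,1]}(\varphi_s-s\tau)=P(\varphi_0,\varphi_1-\tau),\qquad\tau\in\R.
\end{equation}
We will need the known convexity of $d_1$, together with its equality case.

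\begin{lemma}\label{lem: convex}
Any two geodesics $\varphi_s,\psi_s$ in $\E^1$ satisfy
$$d_1(\varphi_s,\psi_s)\leq(1-s)d_1(\varphi_0,\psi_0)+s\,d_1(\varphi_1,\psi_1).$$
If equality holds for all $s$, then $s\mapsto P(\varphi_s,\psi_s)$ is a geodesic.
\end{lemma}

\begin{proof}
Let $\gamma_s$ be the geodesic joining $P(\varphi_0,\psi_0)$ and $P(\varphi_1,\psi_1)$. It lies below both $\varphi_s$ and $\psi_s$, so $\gamma_s\leq P(\varphi_s,\psi_s)$. By \eqref{eq: d1}, the right side of the inequality exceeds the left side by $2I(P(\varphi_s,\psi_s))-2I(\gamma_s)$. Both claims now follow from strict monotonicity of $I$.
\end{proof}

\section{Plurisubharmonicity of flat maps}\label{sec: psh}

Our first lemma is a standard feature of affine maps into spaces with a convex metric (cf.\ \cite{LS07}).

\begin{lemma}\label{lem: parallel}
If $u:\Omega\to\E^1$ is flat, then $d_1(u_t,u_{t+a})$ does not depend on $t$. The same holds for $d_2$ if $u$ takes values in $\E^2$. Up to a linear change of variables, the injective flat maps $\R^m\to\E^2$ are exactly the $m$-flats.
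\end{lemma}

\begin{proof}
Let $d$ be either metric, and let $\ell(t,a)$ be the speed of $s\mapsto u_{t+sa}$. Given $t,t'\in\Omega$, we can write $t'=(1-\theta)o+\theta t$ with $o\in\Omega$ and $\theta\in(0,1)$, since $\Omega$ is open. For small $s>0$ we apply convexity of $d$ to the geodesics from $u_o$ to $u_t$ and from $u_o$ to $u_{t+sa}$. This gives
$$\theta s\,\ell(t',a)=d(u_{t'},u_{t'+\theta sa})\leq\theta\,d(u_t,u_{t+sa})=\theta s\,\ell(t,a).$$
By symmetry $\ell(t,a)=\ell(t',a)$.

Thus an injective flat map $\R^m\to\E^2$ pulls $d_2$ back to a norm, and a CAT(0) norm is Euclidean \cite[II.1.14]{BH99}. Conversely, isometric embeddings are flat, by uniqueness of $d_2$-geodesics.
\end{proof}

The key observation is that partial Legendre transforms preserve flatness. This lets us apply \eqref{eq: roof} one variable at a time.

\begin{prop}\label{prop: box}
Let $u:\Omega\to\E^1$ be flat, let $Q\subset\Omega$ be a product of compact intervals, and let $\tau\in\R^m$. Then $v^Q_\tau:=\inf_{t\in Q}(u_t-\tau\cdot t)$ belongs to $\E^1$.
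\end{prop}

\begin{proof}
Fix $a\in\R^m$ and $\sigma\in\R$. By \eqref{eq: roof}, on the open convex set $\Omega\cap(\Omega-a)$ we have
$$u'_t:=\inf_{s\in[0,1]}(u_{t+sa}-s\sigma)=P(u_t,u_{t+a}-\sigma)\in\E^1.$$
The map $(t,r)\mapsto u_t+r$ is flat on $\Omega\times\R$. By Lemma \ref{lem: parallel}, $d_1(u_t,u_{t+a}-\sigma)$ is therefore independent of $t$. The equality case of Lemma \ref{lem: convex} shows that $t\mapsto u'_t$ is flat. The proposition follows by repeating this operation $m$ times, with $a$ running through the edge vectors of $Q$ and with $\sigma=\tau\cdot a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: char}]
Assume (ii). The restriction of $u$ to a segment is a subgeodesic, so it lies below the geodesic with the same endpoints. The two curves have the same energy, hence they coincide. This gives (i).

Assume (i). Then $I(u_t)$ is affine. For each $x\in X$ the function $t\mapsto u_t(x)$ is convex, and is either finite or identically $-\infty$. Legendre duality gives
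$$u_t=\sup_{\tau\in\R^m}(v^Q_\tau+\tau\cdot t),\qquad t\in Q.$$
By Proposition \ref{prop: box}, $U$ is thus locally a supremum of $\pi^*\omega$-psh functions. It remains to check that $U$ is usc. Given $t_0\in\Omega$, convexity gives a bound $u_t\leq C$ for $t$ in a box around $t_0$. For any $\varepsilon\in(0,1)$ it follows that $u_t\leq(1-\varepsilon)u_{t_0}+\varepsilon C$ once $t$ is close enough to $t_0$. Hence $U$ is usc, and (ii) holds.

From now on each $u_t$ is bounded and $U$ is $\pi^*\omega$-psh. By convexity in $t$, $U$ is locally bounded. Let $\Theta:=\pi^*\omega+\ddbar U$. The function $z\mapsto I(u_{\textup{Re}\,z})$ is psh, and its complex Hessian is a positive multiple of the fiber integral of $\Theta^{n+1}$ \cite[Proposition 6.2]{BBGZ13}. So (iii) implies (ii).

Lastly, we show that (i) implies (iii). Let $\beta:=\ddbar|z|^2$. We claim that for $1\leq j\leq m$, and every monomial $S$ of degree $j-1$ in $\Theta$ and $\pi^*\omega$,
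\begin{equation}\label{eq: claim}
\Theta^{n+1}\wedge S\wedge\beta^{m-j}=0.
\end{equation}
Consider a slice of $\Omega^\C\times X$ obtained by fixing $m-j$ of the coordinates of $z$. If we fix $j-1$ further coordinates, then $U$ becomes a geodesic, so the local potentials of $\Theta$ are maximal on all these smaller slices. By restricting competitors, we see that they are maximal on the original slice too. Hence $\Theta^{n+j}=0$ there \cite{BT82}. Integrating over the slices gives \eqref{eq: claim} for $S=\Theta^{j-1}$. In particular, \eqref{eq: claim} holds for $j=1$.

Suppose that \eqref{eq: claim} holds for $j-1$. Let $S'$ be a monomial of degree $j-2$, and let $\chi\geq0$ be a test function on $\Omega^\C$. Since $\pm\ddbar\chi\leq C\beta$, we get
$$\int\chi\,(\Theta-\pi^*\omega)\wedge\Theta^{n+1}\wedge S'\wedge\beta^{m-j}=\int U\,\ddbar\chi\wedge\Theta^{n+1}\wedge S'\wedge\beta^{m-j}=0.$$
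So the integral of $\chi$ against the positive measure in \eqref{eq: claim} does not depend on $S$, and it vanishes by the previous paragraph. This proves the claim. Summing, we obtain $\Theta^{n+1}\wedge(\pi^*\omega+\beta)^{m-1}=0$, hence $\Theta^{n+1}=0$.
\end{proof}

\section{The rank bound}\label{sec: rank}

In this section $u:\R^m\to\E^1$ is a flat map. We consider its Legendre transform
$$v_\tau:=\inf_{t\in\R^m}(u_t-\tau\cdot t)\leq u_0,\qquad\tau\in\R^m.$$
This is a decreasing limit of potentials $v^Q_\tau$, so it is either $\omega$-psh or identically $-\infty$. It is also concave in $\tau$. Hence $\Lambda:=\{\tau \textup{ s.t. } v_\tau\not\equiv-\infty\}$ is convex, and Legendre duality gives $u_t=\sup_{\tau\in\Lambda}(v_\tau+\tau\cdot t)$. In particular, $\Lambda$ is non-empty. It is also bounded, because $\sup_Xu_t\leq C(1+d_1(0,u_t))$ grows at most linearly along each coordinate axis.

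Let $\Delta$ be the relative interior of $\Lambda$, and let $k:=\dim\Delta$. By concavity, at every point where some $v_{\tau_0}$ with $\tau_0\in\Delta$ is finite, the supremum can be restricted to $\Delta$. Thus
\begin{equation}\label{eq: inverse}
u_t=\sup_{\tau\in\Delta}(v_\tau+\tau\cdot t)\quad\textup{q.e.}
\end{equation}

We say that the hyperplane $\{\tau\cdot a=s\}$ \emph{cuts} $\Delta$ if there are $\tau^\pm\in\Delta$ with $\tau^-\cdot a<s<\tau^+\cdot a$. The next lemma is the zero mass property of geodesic lines (cf.\ \cite{DM25}). We include a proof.

\begin{lemma}\label{lem: zero}
If $\{\tau\cdot a=s\}$ cuts $\Delta$, then $\psi:=\inf_{r\in\R}(u_{ra}-rs)$ is $\omega$-psh and $\vol(\psi)=0$.
\end{lemma}

\begin{proof}
By \eqref{eq: roof}, $\psi$ is the decreasing limit, as $R\to\infty$, of
$$\psi_R:=P(u_{-Ra}+Rs,\,u_{Ra}-Rs)\leq u_0.$$
It is $\omega$-psh, as it dominates $v_\tau$ for any $\tau\in\Delta$ on the hyperplane. Let
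$$f_R:=\min(u_{-Ra}+Rs,\,u_{Ra}-Rs)-u_0,$$
a quasi-continuous function defined q.e. By convexity in $r$, the sets $\{f_R>0\}$ increase with $R$. Hence (V3) shows that $\MA(\psi_{R'})$ does not charge $\{f_R>0\}$ for $R'\geq R$. Applying (V2) with $\chi=\min(1,\max(f_R,0))$, we see that $\MA(\psi)$ does not charge this set either.

Finally, $u_{\pm Ra}\geq v_{\tau^\pm}\pm R\,\tau^\pm\cdot a$, so $f_R\to\infty$ wherever $v_{\tau^+}$ and $v_{\tau^-}$ are finite. Thus the sets $\{f_R>0\}$ exhaust $X$ up to a pluripolar set.
\end{proof}

For a non-empty convex set $K\subset\Delta$ we introduce
$$w_K:=\usc\Big(\sup_{\tau\in K}v_\tau\Big)\in\PSH(X,\omega).$$

\begin{lemma}\label{lem: super}
Suppose that $\{\tau\cdot a=s\}$ cuts $\Delta$, and that both sets $K^\pm:=K\cap\{\pm(\tau\cdot a-s)\geq0\}$ are non-empty. Then $\vol(w_{K^+})+\vol(w_{K^-})\leq\vol(w_K)$.
\end{lemma}

\begin{proof}
Since $K$ is convex, there is a point $\tau\in K^+\cap K^-$. The potential $v_\tau$ lies below both $w_{K^\pm}$, so $P(w_{K^+},w_{K^-})$ exists. By the definition of the Legendre transform, $w_{K^+}\leq u_{ra}-rs$ for $r\geq0$, and $w_{K^-}\leq u_{ra}-rs$ for $r\leq0$. Hence $P(w_{K^+},w_{K^-})\leq\psi$, with $\psi$ as in Lemma \ref{lem: zero}. By (V1), this envelope has zero volume. Since $\max(w_{K^+},w_{K^-})=w_K$, the result follows from (V4).
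\end{proof}

\begin{prop}\label{prop: count}
Let $\tau_0\in\Delta$, and let $0\leq j\leq n$ satisfy $j>n-k$. Then
$$A_j:=\int_X\MA(v_{\tau_0}^{(j)},0^{(n-j)})=0.$$
Consequently $k\leq n$. If $k=n$, then $v_\tau$ is polar for all $\tau\in\Delta$.
\end{prop}

\begin{proof}
The assumption on $j$ forces $k\geq1$. Let $\lambda>0$ be small, and tile the affine span of $\Delta$ by closed cubes of side $4\lambda\,\textup{diam}\,\Delta$. Every hyperplane of this grid that meets $\Delta$ cuts $\Delta$. We apply Lemma \ref{lem: super} repeatedly, splitting along these hyperplanes one after the other. This gives
\begin{equation}\label{eq: sum}
\sum_{C}\vol(w_{C\cap\Delta})\leq\vol(w_\Delta)\leq1,
\end{equation}
where $C$ runs over the cubes whose relative interior meets $\Delta$.

At least $b\lambda^{-k}$ cubes have their center in $\frac12(\tau_0+\Delta)$, where $b>0$ does not depend on $\lambda$. Let $C$ be one of them, with center $\frac12(\tau_0+\tau)$. The set
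$$\tfrac12\tau_0+(\tfrac12-\lambda)\tau+\lambda\Delta$$
contains this center and has diameter $\lambda\,\textup{diam}\,\Delta$, so it lies in $C\cap\Delta$. By concavity of the Legendre transform and \eqref{eq: inverse},
$$\tfrac12v_{\tau_0}+(\tfrac12-\lambda)v_\tau+\lambda u_0\leq w_{C\cap\Delta}.$$
We expand the volume of the left side by multilinearity and keep a single term. Using (V1) and \eqref{eq: full}, we get
$$\vol(w_{C\cap\Delta})\geq2^{-j}\lambda^{n-j}\int_X\MA(v_{\tau_0}^{(j)},u_0^{(n-j)})=2^{-j}\lambda^{n-j}A_j.$$
Now \eqref{eq: sum} gives $2^{-j}b\,\lambda^{n-j-k}A_j\leq1$. Letting $\lambda\to0$, we conclude that $A_j=0$.

Since $A_0=1$, we must have $k\leq n$. The last assertion is the case $j=1$.
\end{proof}

\begin{theorem}\label{thm: bound}
If $u:\R^m\to\E^1$ is injective and flat, then $m\leq n+1$. If $m=n+1$, then $\Delta$ has dimension $n$ and its affine span does not contain $0$.
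\end{theorem}

\begin{proof}
Let $W$ be the space of vectors $a\in\R^m$ for which $\tau\cdot a$ takes a constant value $\ell(a)$ on $\Delta$. It has dimension $m-k$. By \eqref{eq: inverse}, $u_a=u_0+\ell(a)$ for $a\in W$, so the linear form $\ell:W\to\R$ is injective. Hence $m\leq k+1\leq n+1$, by Proposition \ref{prop: count}. If $m=n+1$, then $k=n$ and $\ell\neq0$, which is the second assertion.
\end{proof}

\section{Flats of top dimension}\label{sec: top}

\subsection{Affine families of polar potentials}

We first show that a polar potential has no minorants other than the trivial ones.

\begin{lemma}\label{lem: minimal}
Let $\varphi,\psi\in\PSH(X,\omega)$ with $\varphi\leq\psi$. If $\psi$ is polar, then $\psi-\varphi$ is constant.
\end{lemma}

\begin{proof}
The $\omega$-psh function $\chi:=\log(e^\varphi+e^\psi)$ satisfies $\chi\leq\psi+\log2$. By (V1) it is polar, so $\omega_\chi$ is singular with respect to Lebesgue measure. On the other hand,
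$$\omega_\chi\geq\frac{e^{\varphi+\psi}}{(e^\varphi+e^\psi)^2}\,i\partial(\varphi-\psi)\wedge\bar\partial(\varphi-\psi).$$
For smooth potentials this is a direct computation, and in general it follows by local mollification and Fatou's lemma. Hence $\varphi-\psi\in W^{1,1}(X)$ has zero gradient a.e.
\end{proof}

In the rest of this subsection, $\Delta\subset\R^n$ is a bounded open convex set containing $0$, and $\Delta\ni\tau\mapsto G_\tau$ is an arbitrary affine family of polar potentials. Since $\Delta$ is open, the pluripolar set $N:=\{G_\tau=-\infty\}$ does not depend on $\tau$. On its complement we can write
$$G_\tau=G_0+\tau\cdot Y,\qquad Y=(Y_1,\ldots,Y_n):X\setminus N\to\R^n,$$
where $Y$ is plurifinely continuous and quasi-continuous. The average of $G_\tau$ over $X$ is affine in $\tau$, so the family is uniformly bounded above.

Let $\mathcal C$ be the convex set of functions $\Phi:\R^n\to\R$ that are suprema of affine functions $y\mapsto\tau\cdot y-b$ with $\tau\in\Delta$. Taking the regularized supremum of the corresponding potentials $G_\tau-b$, we obtain $\varphi_\Phi\in\PSH(X,\omega)$ with
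$$\varphi_\Phi=G_0+\Phi(Y)\quad\textup{q.e.}$$
In particular, $\varphi_\Phi$ is affine in $\Phi$.

We denote by $\MA_\R(\Phi)$ the real Monge--Amp\`ere measure $B\mapsto|\partial\Phi(B)|$, and by $\MA_\R(\Phi_1,\ldots,\Phi_n)$ its polarization. These measures are weakly continuous under locally uniform convergence. On a toric manifold, with $Y$ the logarithm map, the next formula is classical (see \cite{CGSZ19}). We show that it requires no symmetry.

\begin{prop}\label{prop: push}
There is a constant $\kappa\geq0$ such that, for all $\Phi_1,\ldots,\Phi_n\in\mathcal C$,
$$Y_*\MA(\varphi_{\Phi_1},\ldots,\varphi_{\Phi_n})=\kappa\,\MA_\R(\Phi_1,\ldots,\Phi_n).$$
\end{prop}

\begin{proof}
For a compact convex polytope $K\subset\Delta$, let $\mu(K):=\vol(\max_{\tau\in K}G_\tau)$. By (V1), $\mu$ is monotone, and any mixed Monge--Amp\`ere measure with a polar entry vanishes. Multilinearity then gives
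\begin{equation}\label{eq: homog}
\mu((1-\lambda)\tau+\lambda K)=\lambda^n\mu(K),\qquad\tau\in\Delta,\ 0<\lambda\leq1.
\end{equation}

Let $\Phi$ be a maximum of finitely many affine functions, whose slopes have convex hull $K\subset\Delta$. By (V1), $\vol(\varphi_\Phi)=\mu(K)$. We partition $\R^n$ into the finitely many cells $C$ on which the subdifferential $\partial\Phi$ equals a fixed polytope $K_C$. Let $\Phi_C$ be the maximum of the affine functions that are active on $C$. Then $\Phi=\Phi_C$ in a neighborhood of $C$, so plurifine locality gives
\begin{equation}\label{eq: cell}
\big(Y_*\MA(\varphi_\Phi)\big)(C)=\big(Y_*\MA(\varphi_{\Phi_C})\big)(C)\leq\mu(K_C).
\end{equation}
We will apply this in particular to
$$\Phi^{K,\delta}(y):=\max_{\tau\in K}\Big(\tau\cdot y-\sum_j\theta(\tau_j)\Big),$$
where $\theta$ is convex and piecewise linear, with set of break points $\delta\mathbb Z$. For this function, the $K_C$ are the faces of the pieces into which the grid of mesh $\delta$ divides $K$.

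We first show that $\mu(K)=0$ when $d:=\dim K<n$. Fix a polytope $K'\subset\Delta$ containing $K$ in its interior. The function $\Phi^{K,\delta}$ has $O(\delta^{-d})$ cells. Each $K_C$ is contained in $(1-\lambda)\tau+\lambda K'$, with $\tau\in K_C$ and $\lambda=O(\delta)$. By \eqref{eq: homog} and \eqref{eq: cell}, $\mu(K)\leq\sum_C\mu(K_C)=O(\delta^{n-d})$, so $\mu(K)=0$.

It follows from \eqref{eq: cell} that $Y_*\MA(\varphi_\Phi)$ is carried by the cells with $\dim K_C=n$, which are points. Applied to $\Phi_C$, the same fact shows that equality holds in \eqref{eq: cell} for these cells. Hence
\begin{equation}\label{eq: atoms}
Y_*\MA(\varphi_\Phi)=\sum_{\dim\partial\Phi(y)=n}\mu(\partial\Phi(y))\,\delta_y.
\end{equation}
Taking total masses for $\Phi=\Phi^{K,\delta}$, we see that $\mu$ is additive under subdivision by a grid.

Next, $\mu$ is translation invariant. Indeed, let $K$ and $K+a$ lie in $\Delta$. For small $\lambda$ the point $\tau:=\lambda a/(1-\lambda)$ is in $\Delta$, and $(1-\lambda)\tau+\lambda K=\lambda(K+a)$. By \eqref{eq: homog}, $\mu(K)=\mu(K+a)$. Using \eqref{eq: homog} again, there is $\kappa\geq0$ such that $\mu$ takes the value $\kappa\delta^n$ on every coordinate cube of side $\delta$ in $\Delta$. Additivity and monotonicity now give $\mu(K)=\kappa|K|$ for all $K$. Thus \eqref{eq: atoms} reads
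$$Y_*\MA(\varphi_\Phi)=\kappa\,\MA_\R(\Phi).$$

A general $\Phi\in\mathcal C$ is an increasing, locally uniform limit of finite maxima $\Phi^l$, and $\varphi_{\Phi^l}$ increases a.e.\ to $\varphi_\Phi$. For $0\leq g\in C_c(\R^n)$ the function $g(Y)$ is bounded and quasi-continuous, so (V2) lets us pass to the limit. The mixed formula follows by polarization.
\end{proof}

\subsection{Classification and existence}

Suppose that $\Delta$, $G_\tau$ and $c$ are as in Theorem \ref{thm: class}. After a linear change of variables, $\Delta$ lies in $\R^n\times\{1\}$ and contains $(0,1)$. We then regard $\Delta$ as a subset of $\R^n$, so that the previous subsection applies. The function
$$F(y):=\sup_{\tau\in\Delta}(\tau\cdot y-c(\tau))$$
is finite and Lipschitz, and it belongs to $\mathcal C$. With $F_t:=F(\cdot+t)$, formula \eqref{eq: class} becomes
\begin{equation}\label{eq: normal}
u_{(t,r)}=\varphi_{F_t}+r,\qquad(t,r)\in\R^n\times\R.
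\end{equation}

\begin{proof}[Proof of Theorem \ref{thm: class}]
Let $u:\R^{n+1}\to\E^1$ be injective and flat. By Theorem \ref{thm: bound}, the set $\Delta$ of Section \ref{sec: rank} has the required form. By Proposition \ref{prop: count}, each $v_\tau$ with $\tau\in\Delta$ is polar. Let $-c(\tau)$ be the average of $v_\tau$ with respect to $\omega^n$. Then $c$ is convex, and $G_\tau:=v_\tau+c(\tau)$ has average zero. By concavity,
$$(1-s)v_\sigma+sv_\tau\leq v_{(1-s)\sigma+s\tau},\qquad\sigma,\tau\in\Delta,\ s\in(0,1).$$
Lemma \ref{lem: minimal} shows that the two sides differ by a constant. Hence $G_\tau$ is affine in $\tau$, and \eqref{eq: class} follows from \eqref{eq: inverse}.

Conversely, let $u:\R^{n+1}\to\E^1$ be given by \eqref{eq: class}. The supremum there is uniformly Lipschitz in $t$. So regularizing it in $x$ is the same as regularizing it in $(t,x)$, and $U$ is $\pi^*\omega$-psh. In the coordinates of \eqref{eq: normal}, formula \eqref{eq: energy} and Proposition \ref{prop: push} give
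$$I(\varphi_{F_{t+a}})-I(\varphi_{F_t})=\frac{\kappa}{n+1}\sum_{j=0}^n\int_{\R^n}(F_{t+a}-F_t)\,\MA_\R(F_{t+a}^{(j)},F_t^{(n-j)}).$$
By translation invariance, the right side does not depend on $t$. As $t\mapsto I(\varphi_{F_t})$ is Lipschitz, it must be affine. By Theorem \ref{thm: char}, $u$ is flat.

If $u$ were not injective, it would be constant along some line $t+\R a$ in $\R^{n+1}$ with $a\neq0$. Since $\Delta$ spans $\R^{n+1}$, there is $\tau\in\Delta$ with $\tau\cdot a\neq0$. This contradicts the bound $u_{t+sa}\geq G_\tau-c(\tau)+\tau\cdot(t+sa)$, which holds for all $s\in\R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: rank}]
The upper bound is Theorem \ref{thm: bound}. Suppose that $\{\omega\}\in NS_\R(X)$. Since the K\"ahler cone is open, Kodaira's embedding theorem allows us to write $\{\omega\}=\sum_la_lc_1(L_l)$, a finite sum with $a_l>0$ and $L_l$ very ample. We choose general divisors $D_{jl}\in|L_l|$ for $0\leq j\leq n$, and potentials $\psi_j$ with $\omega_{\psi_j}=\sum_la_l[D_{jl}]$. The supports of these $n+1$ currents have no common point, so
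$$u_t:=\max_{0\leq j\leq n}(\psi_j+t_j)$$
is bounded for each $t\in\R^{n+1}$. This map has the form \eqref{eq: class}, with $\Delta$ the open standard simplex, $G_\tau=\sum_j\tau_j\psi_j$ and $c=0$. By Theorem \ref{thm: class} and Lemma \ref{lem: parallel}, its image is an $(n+1)$-flat of $\E^2$.
\end{proof}

\section{Toric rigidity}\label{sec: toric}

Suppose that an $(n+1)$-flat passes through $\varphi\in\mathcal H_\omega$. We replace $\omega$ by $\omega_\varphi$ and translate the parameter, so that $u_0=0$. By Theorem \ref{thm: class}, the flat has the form \eqref{eq: normal}, with $\varphi_F=0$. Therefore
\begin{equation}\label{eq: base}
G_0=-F(Y)\quad\textup{and}\quad\varphi_\Phi=(\Phi-F)(Y)\quad\textup{q.e.},\qquad\Phi\in\mathcal C.
\end{equation}
Since $\vol(\varphi_F)=1$, the constant $\kappa$ of Proposition \ref{prop: push} is positive.

If $\Phi$ is convex and $\Phi-F$ is bounded, then the Legendre transform of $\Phi$ is finite on $\Delta$ and infinite outside $\overline\Delta$. Hence $\Phi\in\mathcal C$, and $\varphi_\Phi$ is bounded.

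The difficulty is that the poles of $Y$ could a priori be dense in $X$. The next two lemmas rule this out, using that $\omega$ is a K\"ahler form.

\begin{lemma}\label{lem: strict}
$F$ is strictly convex.
\end{lemma}

\begin{proof}
Otherwise there are a line $\ell\subset\R^n$ and an open ball $B$ centered on $\ell$, such that $F$ is affine on $B\cap\ell$. Choose $\varepsilon>0$ with $\{|\tau|\leq\varepsilon\}\subset\Delta$, and let
$$\Phi:=\max\big(F-C,\ \varepsilon\,\textup{dist}(\cdot,\ell)\big),\qquad\Psi:=\max\big(F-C,\ \varepsilon\sqrt{1+|y|^2}\big).$$
We take $C$ so large that the second terms dominate on $B$. Since $F(y)-\varepsilon|y|$ is bounded below, $\Phi-F$ and $\Psi-F$ are bounded.

There is $b>0$ such that every convex function $f$ satisfies
\begin{equation}\label{eq: line}
\MA_\R(f,\Phi^{(n-1)})=b\,(f|_\ell)''\quad\textup{on }B,
\end{equation}
where the right side is a measure carried by $\ell$. For smooth $f$ this follows by approximating $\textup{dist}(\cdot,\ell)$ with smooth convex functions of the $n-1$ variables transverse to $\ell$. The general case follows by approximating $f$.

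Let $S:=\omega_{\varphi_\Phi}^{n-1}$, a closed positive current that does not charge pluripolar sets. We apply Proposition \ref{prop: push} and \eqref{eq: line} with $f=F$. As $\varphi_F=0$, we find that $\omega\wedge S$ has no mass on $Y^{-1}(B)$. Since $\omega$ is K\"ahler, the current $S$ itself has no mass on $Y^{-1}(B)$.

Now pick $g\in C_c^\infty(B)$, not identically zero on $\ell$, and so small in $C^2$ that $\Psi+g$ is convex. Then $(\varphi_{\Psi+g}-\varphi_\Psi)S=g(Y)S=0$. Applying $\ddbar$ gives
$$\omega_{\varphi_{\Psi+g}}\wedge S=\omega_{\varphi_\Psi}\wedge S.$$
We push this identity forward by $Y$. Proposition \ref{prop: push} and \eqref{eq: line} give $(g|_\ell)''=0$, which is impossible for a non-zero function with compact support.
\end{proof}

\begin{lemma}\label{lem: open}
There is an open set $X^\circ\subset X\setminus N$ with pluripolar complement, on which $Y$ is pluriharmonic and $\omega=\ddbar F(Y)$. Moreover, $F$ is smooth near $Y(X^\circ)$, and $\partial Y_1,\ldots,\partial Y_n$ are linearly independent at each point of $X^\circ$.
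\end{lemma}

\begin{proof}
All subgradients of $F$ lie in $\Delta$. Indeed, they lie in $\overline\Delta$. If some $\tau\in\partial F(y)$ were on the boundary, and $a$ were an outer normal of $\Delta$ at $\tau$, then $F$ would be affine on the ray $y+\R_+a$. This is excluded by Lemma \ref{lem: strict}.

Let $F^R\in\mathcal C$ be the supremum of the affine functions supporting $F$ at points of $\{|y|\geq R\}$. Then $F^R=F$ on $\{|y|\geq R\}$. We claim that $F^R(y)<F(y)$ when $|y|<R$. Put $\eta:=(R-|y|)/2$. Let $A$ support $F$ at a point $y'$ with $|y'|\geq R$, and let $e$ be the unit vector pointing from $y$ to $y'$. The function $F-A$ is non-negative and non-increasing along the segment from $y$ to $y'$. Hence
$$(F-A)(y)\geq F(y)-2F(y+\eta e)+F(y+2\eta e).$$
By strict convexity, the right side has a positive minimum over all unit vectors $e$. This proves the claim.

The set $X_R:=\{\varphi_{F^R}<0\}$ is open, as $\varphi_{F^R}$ is usc. By \eqref{eq: base} and the claim, it agrees with $\{|Y|<R\}$ up to a pluripolar set. So $X^\circ:=\bigcup_{R\in\mathbb N}X_R$ has pluripolar complement. On $X_R$, each $G_\tau=\tau\cdot Y-F(Y)$ is bounded q.e., hence bounded everywhere. Its current therefore does not charge pluripolar subsets of $X_R$. Since $G_\tau$ is polar, we get $\omega_{G_\tau}=0$ on $X^\circ$ for all $\tau\in\Delta$. Thus $Y$ is pluriharmonic on $X^\circ$, and $F(Y)=-G_0$ is a smooth potential for $\omega$ there.

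Near $x\in X^\circ$ we write $Y=\textup{Re}\,\zeta$, with $\zeta$ a holomorphic map to $\C^n$. The strictly psh function $F(Y)$ is constant on the fibers of $\zeta$, so these fibers are discrete. Hence $\zeta$ is a finite branched covering from a neighborhood of $x$ onto a neighborhood of $\zeta(x)$. Its critical values form a proper analytic subset, which cannot contain an open piece of $\zeta(x)+i\R^n$. So there is a regular point $x'$ of $\zeta$ with $Y(x')=Y(x)$. As $F(Y)$ is smooth near $x'$, the function $F$ is smooth near $Y(x)$. Near $x$ we can now write
$$\omega=\sum_{j,l}\frac{\partial^2F}{\partial y_j\partial y_l}(Y)\,i\partial Y_j\wedge\bar\partial Y_l,$$
and positivity of $\omega$ forces the $\partial Y_j$ to be independent at $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: toric}]
If $\omega_\varphi$ is toric, then the complexified torus and the constants generate an $(n+1)$-flat through $\varphi$, as recalled in Section \ref{sec: motivation}.

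For the converse we keep the notation of this section. The closed pluripolar set $X\setminus X^\circ$ has zero $(2n-1)$-dimensional Hausdorff measure. Hence $X^\circ$ is connected, and its intrinsic Riemannian distance is the restriction of the distance on $X$.

Let $V_1,\ldots,V_n$ be the holomorphic vector fields on $X^\circ$ dual to $2\partial Y_1,\ldots,2\partial Y_n$. In the local coordinates $\zeta$ of the previous proof,
$$V_j=\partial/\partial\zeta_j,\qquad\omega=\ddbar F(\textup{Re}\,\zeta).$$
So the real fields $\xi_j:=\partial/\partial\,\textup{Im}\,\zeta_j$ are commuting Killing fields on $X^\circ$. Up to a constant factor, they have Hamiltonians $h_j:=(\partial F/\partial y_j)(Y)$, and these are invariant under all the $\xi_l$.

Any Killing field satisfies $|\nabla^2\xi|\leq C|\xi|$, where $C$ depends only on the curvature of $(X,\omega)$. Since $X^\circ$ has finite intrinsic diameter, Gronwall's inequality shows that the $\xi_j$ are bounded. Closed pluripolar sets are removable for bounded holomorphic functions, so the $V_j$ extend holomorphically to $X$. The functions $h_j$ are Lipschitz, so they extend as well, and they are Hamiltonians for the extended Killing fields $\xi_j$.

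Let $T$ be the closure, in the isometry group of $X$, of the group generated by the flows of the $\xi_j$. This is a compact torus acting effectively and holomorphically, so it acts freely on a dense open set. It preserves $h=(h_1,\ldots,h_n)$, whose level sets in $X^\circ$ have dimension $n$. Hence $\dim T\leq n$. As the $\xi_j$ are independent, they form a basis of the Lie algebra of $T$. Thus $\omega$ is toric.

It remains to identify the flat. The locus $O\supset X^\circ$ where the $V_j$ are independent is the open orbit of the complexified torus. So $O\simeq\C^n/\Gamma$, with $\Gamma$ a lattice in $i\R^n$, and $V_j=\partial/\partial\zeta_j$ in the linear coordinates $\zeta$ of $\C^n$. Since $X^\circ$ is connected, after a translation we have $Y=\textup{Re}\,\zeta$ on $X^\circ$. Then $\omega=\ddbar F(\textup{Re}\,\zeta)$ on all of $O$, as neither side charges pluripolar sets. By \eqref{eq: base},
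$$\varphi_{F_t}=F(\textup{Re}\,\zeta+t)-F(\textup{Re}\,\zeta)\quad\textup{on }O.$$
Let $g_t$ be the automorphism of $X$ that extends $\zeta\mapsto\zeta+t$. We obtain $\omega_{\varphi_{F_t}}=g_t^*\omega$ on $O$, and hence on $X$, because $\varphi_{F_t}$ is bounded. By \eqref{eq: normal}, the flat lies in $\mathcal H_\omega$, and its K\"ahler forms make up the orbit of $\omega$.
\end{proof}

\end{document}
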